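\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\QDM}{\mathrm{QDM}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\corr}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Crepant transformations from circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

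\begin{abstract}
We prove the genus zero crepant transformation conjecture for projective Gorenstein orbifolds, with analytic continuation understood in the non-archimedean sense, using the Seidel operator of a circle action. As an application, we prove Ruan's cohomological hyperk\"ahler resolution conjecture in the projective case.
\end{abstract}
\maketitle

\section{Introduction}
A theorem of Li and Ruan~\cite{LR} says that a flop of smooth threefolds preserves quantum cohomology up to analytic continuation. Ruan~\cite{R1,R2} conjectured that the same holds for birational minimal models in every dimension, and for a Gorenstein orbifold and its crepant resolution. These statements are known together as the \textbf{crepant transformation conjecture}. Bryan and Graber~\cite{BG} formulated it as an isomorphism of Frobenius manifolds under a hard Lefschetz condition. In general one expects an isomorphism of quantum $D$-modules, given by a linear symplectic map between Givental's cones~\cite{CIT,CoR}. One case involves no continuation. Ruan's \textbf{cohomological hyperk\"ahler resolution conjecture}~\cite{R2} predicts that the Chen--Ruan ring of a holomorphic symplectic orbifold is the cohomology ring of any crepant resolution.

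Our starting point is a method of Hwang and Suh~\cite{HS}. For a semifree Hamiltonian circle action on a Fano manifold, they showed that the Seidel element is the class of the maximal fixed component, up to a Novikov monomial. From its action on quantum cohomology they obtained nonzero Gromov--Witten invariants joining the maximum to the other fixed components. Consider the simplest case, the rotation of~$\PP^1$. The Seidel elements of the action and of its inverse are given by $[0]$ and~$[\infty]$, whose product is the Novikov variable~$\fq$. If $\lambda=[0]-[\infty]$ is the equivariant parameter, then $s=[0]$ satisfies
\begin{equation}\label{eq:conic}
s(s-\lambda)=\fq .
\end{equation}
The two fixed points correspond to the two roots
\[
s_+=\lambda+\fq/\lambda+\cdots,\qquad s_-=-\fq/\lambda+\cdots .
\]
Since \eqref{eq:conic} is irreducible, each root is a continuation of the other.

In this paper, we place two birational orbifolds at the two ends of a circle action. Each end gives a summand of the equivariant quantum cohomology. A general orbit closure is a copy of~$\PP^1$, and we use it to show that the two summands are exchanged together with the two roots of~\eqref{eq:conic}.

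We fix some terminology. An \textbf{orbifold} is a connected smooth proper Deligne--Mumford stack over~$\C$ with trivial generic stabilizer and projective coarse space. It is \textbf{Gorenstein} if all ages are integers. Its Chen--Ruan cohomology over~$\C$ is denoted by~$H(X)$. Gorenstein orbifolds $X_+$ and $X_-$ are related by a \textbf{crepant transformation} if they have morphisms to a projective variety~$B$, they are birational over~$B$, and $K_{X_+}$ and $K_{X_-}$ are nef over~$B$. This includes an orbifold and its crepant resolution, the two sides of a flop, and two smooth minimal models, where $B$ is a point.

Given variables $q=(q_1,\dots,q_m)$ and a nonconstant monomial $\fq$ in~$q$, put
\[
\K=\operatorname{Frac}\big(\C[\lambda][[q]]\big)(s),\qquad
\LL=\operatorname{Frac}\big(\C[\lambda^{\pm1/2}][[q]][\log\lambda,\log q]\big),
\]
where $s$ satisfies~\eqref{eq:conic}. These are differential fields with constants~$\C$. The \textbf{two branches} $\iota_\pm\colon\K\to\LL$ are the embeddings given by $s\mapsto s_\pm$. If the $q_i$ take nonzero values of norm less than one in a Novikov field, then elements of $\C[\lambda][[q]][s]$ are analytic functions on the annulus $|\fq|\le|s|\le1$, and $\iota_\pm$ are their expansions on its two boundary circles. Thus passing from $\iota_+$ to $\iota_-$ is non-archimedean analytic continuation. We apply field embeddings coefficientwise to series in other variables. The big quantum ring $QH(X,\tau)$, the quantum $D$-module $\QDM(X,\tau)$ and the fundamental solution $M_X(\tau)$ are recalled in Section~\ref{sec:Seidel}.

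\begin{thm}\label{thm:main}
Let $X_\pm$ be related by a crepant transformation. There are variables $q,Q,t$, a monomial~$\fq$, and parameters $\tau_\pm=\tau_\pm(\lambda,q,Q,t)$, whose derivatives in~$t$ span $H(X_\pm)$, with the following properties.
\begin{enumerate}[(a)]
\item There are a free $\K[[Q,t,z]]$-module $\cV$ with a flat connection and a pairing, and a $\K[[Q,t]]$-algebra~$Z$, such that
\[
\iota_\pm^*\cV\cong\QDM(X_\pm,\tau_\pm),\qquad \iota_\pm^*Z\cong QH(X_\pm,\tau_\pm).
\]
\item The map $\iota_-\iota_+^{-1}$ extends to an isomorphism $\theta\colon\K_+\to\K_-$ of differential subfields of~$\LL$, where $\K_\pm$ contains the coefficients of $M_{X_\pm}(\tau_\pm)$. There is a degree preserving symplectic $\C[z^{\pm1}]$-linear isomorphism
\[
\U\colon H(X_+)[z^{\pm1}]\to H(X_-)[z^{\pm1}],
\]
commuting with divisor classes from~$B$, such that
\[
M_{X_-}(\tau_-)^{-1}\;\U\;\theta\big(M_{X_+}(\tau_+)\big)
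\]
is an invertible power series in~$z$.
\end{enumerate}
\end{thm}

Givental's cone of $X$ is the union of the spaces $zM_X(\tau)H(X)[[z]]$. So (b) says that $\U$ identifies the two cones after the continuation~$\theta$. The conjecture is often stated under the assumption that the Gromov--Witten potentials converge over~$\C$. We neither assume nor prove this convergence. We also do not treat higher genus, the expected relation of $\U$ to Fourier--Mukai functors, or the specialization of quantum parameters to roots of unity.

The conjecture was known for threefold flops~\cite{LR}, ordinary flops~\cite{LLW,LLQW}, toric wall-crossings and certain complete intersections in them~\cite{CIJ}, and other explicit families. McLean~\cite{ML} compared the small quantum rings of birational Calabi--Yau manifolds, also by exhibiting them as two base changes of one algebra. Theorem~\ref{thm:main} makes no assumption on the exceptional loci or on the symmetry of~$X_\pm$, and it covers big quantum cohomology and orbifolds.

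The closest work in method is Iritani's blow-up formula~\cite{I2}, which builds on~\cite{IK} and is combined with weak factorization in~\cite{KKPY} to compare birational smooth varieties. We take from \cite{IK,I2} the combination of localization, quantum Riemann--Roch and Seidel operators in Proposition~\ref{prop:ends}. The new steps are Propositions~\ref{prop:key} and~\ref{prop:log}, which compare the two ends without any information on the intermediate fixed components.

The next theorem gives the Bryan--Graber form of the conjecture, and the hyperk\"ahler resolution conjecture. The latter was known for Hilbert schemes and generalized Kummer varieties (see \cite{LS,FG,FTV}) and, in the local setting, for linear quotients~\cite{GK}.

\begin{thm}\label{thm:main2}\leavevmode
\begin{enumerate}[(a)]
\item In Theorem~\ref{thm:main}, suppose that an ample class on $B$ satisfies hard Lefschetz on both $H(X_+)$ and $H(X_-)$. Then there are a graded isometry $\U_0\colon H(X_+)\to H(X_-)$ and a constant $c\in H^2(X_-)$ such that $\U_0(1)=1$ and
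\[
\tau_-=\U_0\theta(\tau_+)+c,\qquad \U_0\,\theta(a*_{\tau_+}b)=\U_0a*_{\tau_-}\U_0b .
\]
\item Let $X$ be an orbifold with a holomorphic symplectic form, and let $Y$ be a projective crepant resolution of its coarse space. Then $H^*(Y,\C)$ and $H(X)$ are isomorphic as graded Frobenius algebras.
\end{enumerate}
\end{thm}

Section~\ref{sec:Seidel} constructs the action and collects the results we use. The theorems are proved in Section~\ref{sec:proof}. Section~\ref{sec:example} treats Hilbert schemes and shows that both the nef and the Gorenstein assumptions are needed.

\section{Circle action and Seidel operator}\label{sec:Seidel}
We use the orbifold Gromov--Witten theory of~\cite{AGV}. Odd classes have odd coordinates, and Koszul signs are suppressed. We write $\deg$ for half of the cohomological degree, and put $\deg z=\deg\lambda=1$.

\subsection{Quantum $D$-module}
Let $X$ be an orbifold of dimension~$n$, and let $\phi_b,\phi^b$ be dual bases of $H(X)$ for the Poincar\'e pairing. A \textbf{parameter} is a sum $\tau=\delta+\sigma$, where $\delta$ is a divisor class whose coefficients are logarithms of variables, and $\sigma$ is a class with power series coefficients. Put
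\[
\corr{\gamma_1,\dots,\gamma_k}=\sum_{\beta,j}\frac{e^{\delta\cdot\beta}}{j!}\langle\gamma_1,\dots,\gamma_k,\sigma,\dots,\sigma\rangle_{0,k+j,\beta}.
\]
The ring $QH(X,\tau)$ has the product given by $(a*b,c)=\corr{a,b,c}$. The module $\QDM(X,\tau)$ is $H(X)[[z]]$ over the coefficient ring, with the pairing $(a(-z),b(z))$ and the connection
\[
\nabla_\xi=\xi+z^{-1}(\xi\tau)*,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}E*{}+\mu .
\]
Here $\xi$ is a derivation in the variables, $E=c_1(X)+(1-\deg)\sigma$ and $\mu=\deg-n/2$. The \textbf{fundamental solution} is $M=M_X(\tau)=e^{\delta/z}M^\circ$, where
\[
M^\circ a=a+\sum_b\corr{a,\phi_b/(z-\psi)}\,\phi^b .
\]
Write $\dagger$ for the adjoint followed by $z\mapsto-z$. A map $\U$ is symplectic if $\U^\dagger\U=1$. We have the standard identities
\begin{equation}\label{eq:M}
M\nabla_\xi=\xi M,\qquad M^\dagger M=1,\qquad M\nabla_{z\partial_z}=\big(z\partial_z+\mu-c_1(X)/z\big)M
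\end{equation}
of operators. Also $M1=1+\tau/z+\cdots$, and $M(\tau+h1)=e^{h/z}M(\tau)$ for a scalar~$h$. The first two identities in~\eqref{eq:M} hold in equivariant theory as well, for $\xi$ not involving~$\lambda$. Exponential prefactors are formal symbols with the usual rules for differentiation and translation.

\subsection{The action}
We work with the complexified circle $T=\C^*$. The following is a birational cobordism in the sense of~\cite{Wl}.

\begin{lem}\label{lem:W}
Let $X_\pm$ be orbifolds which are birational over~$B$. There is an orbifold $W$ with a $T$~action and an invariant morphism $g\colon W\to B$ such that the following hold over~$B$.
\begin{enumerate}[(a)]
\item $X_\pm$ is a fixed component. It has an invariant neighborhood which is a line bundle $N_\pm$ of weight $\pm1$ pulled back from the coarse space.
\item For a common dense affine open subset $U$ of $X_\pm$, the space $W$ contains $U\times\PP^1$ as an invariant open subset, with $U\times0\subset X_+$ and $U\times\infty\subset X_-$.
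\end{enumerate}
\end{lem}
\begin{proof}
On each coarse space take the complement of an ample divisor. These two affine varieties have a common principal open subset $U$ without orbifold points. Then $U$ is the complement of an effective ample Cartier divisor $A_\pm$ on each coarse space. Let $N_\pm$ be the total space of $\cO(-A_\pm)$ over~$X_\pm$. The inclusion $\cO(-A_\pm)\subset\cO$ gives a function $a_\pm$ on $N_\pm$, and $\{a_\pm\ne0\}=U\times\C^*$. Glue by $a_+a_-=1$ to obtain a smooth stack $W^\circ$ with a map to~$\PP^1$. The preimages of the two standard charts are $N_\pm$, so $W^\circ$ is separated. The pullbacks of $\cO(A_\pm)$ glue to a line bundle on the coarse space which is ample over~$\PP^1$. Hence the coarse space is quasi-projective. The stack $W^\circ$ has properties (a) and~(b).

We compactify it by the method of~\cite{Kr}. Write $W^\circ=[F/\mathrm{GL}_{n+1}]$, where $F$ is the frame bundle, which is a scheme affine over the coarse space. Pull back a $T$-linearized ample line bundle to~$F$. Then $F$ is covered by affine open sets on which $\mathrm{GL}_{n+1}$-invariant sections do not vanish. A large $(\mathrm{GL}_{n+1}\times T)$-stable space of sections of a power embeds $F$ in projective space so that these open sets are closed in the corresponding affine charts. Thus $F$ lies in the stable locus of its closure. Apply equivariant resolution and then Kirwan's partial desingularization~\cite{Ki}. Both are $T$-equivariant and leave $F$ unchanged. Afterwards all semistable points are stable, so the quotient is an orbifold containing~$W^\circ$. Finally, resolve the rational map to $B$ by blowing up smooth invariant centers outside~$W^\circ$.
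\end{proof}

Let $\cH$ be the equivariant Chen--Ruan cohomology of~$W$. The inertia stack is smooth with projective coarse space, so $\cH$ is free over $\C[\lambda]$ with a perfect pairing. Choose a homogeneous basis $\phi_a$, with coordinates~$t_a$. After inverting~$\lambda$, the space $\cH$ is an orthogonal sum over the fixed components. Let $r_\pm$ be the restriction to $H(X_\pm)$, and let $\pi_\pm$ be the projector onto this summand. Put
\[
\rho_\pm=c_1(N_\pm),\qquad x_\pm=\pm\lambda+\rho_\pm .
\]
The pairing on the summand $H(X_\pm)$ is $(a,b/x_\pm)$.

Choose a basis $p_1,\dots,p_m,P_1,\dots,P_l$ of the rational N\'eron--Severi group of~$W$, consisting of line bundles on the coarse space. We take the $p_i$ ample, and the $P_j$ pulled back from ample bundles on~$B$ and spanning the classes from~$B$. Lift them to equivariant classes of weight zero on~$X_+$. Let $q_i$ and $Q_j$ be the corresponding Novikov variables. Setting $Q=0$ retains exactly the curves contracted by~$g$. Let $f$ be the class of a fiber of $U\times\PP^1\to U$, and put $\fq=\prod q_i^{p_i\cdot f}$.

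The element $\lambda^2+4\fq$ has no square root in the normal domain $\C[\lambda][[q]]$, since its square roots in $\C[\lambda^{\pm1}][[q]]$ involve~$\lambda^{-1}$. So \eqref{eq:conic} is irreducible, and $\K$ and $\iota_\pm$ are well defined.

On $W$ we always use the parameter
\[
\sum p_i\log q_i+\sum P_j\log Q_j+t,\qquad t=\sum t_a\phi_a .
\]
The structure constants lie in $\C[\lambda][[q,Q,t]]$. By virtual localization~\cite{GP}, the coefficients of $M_W^\circ$ are rational in~$z$, and we expand them at $z=0$. Put
\[
\Lambda=\C[\lambda^{\pm1}][[q,Q,t]],\qquad \Pi_\pm=M_W^{-1}\pi_\pm M_W .
\]
The projectors $\Pi_\pm$ are homogeneous, and they commute with the connection by~\eqref{eq:M}. The \textbf{origin} is the point $q=Q=t=0$.

\subsection{Seidel operator}
The Seidel representation~\cite{Se} has an equivariant lift, also called the shift operator. For varieties, the next formula is due to \cite{BMO,I1}; see also~\cite{IK}. We recall the argument, which applies to $W$ because the stabilizers act trivially on~$N_\pm$.

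\begin{prop}\label{prop:shift}
There is an operator $\Se=S(z)e^{-z\partial_\lambda}$, where $S(z)$ is a matrix over $\C[\lambda,z][[q,Q,t]]$ in the basis~$\phi_a$, which commutes with $\Pi_\pm$ and satisfies
\[
r_+M_W\Se=x_+\,e^{-z\partial_\lambda}r_+M_W,\qquad
r_-M_W\Se=(x_-+z)^{-1}e^{-z\partial_\lambda}r_-M_W .
\]
\end{prop}
\begin{proof}
Let $\widehat W\to\PP^1$ be the $W$-bundle associated with the action, with the sign for which $N_+$ has degree $-1$ on the constant sections in $X_+\times\PP^1$. Let $\beta_+$ be the class of these sections. A second torus rotates the base with tangent weight $-z$ at~$0$, and fixes the fiber over $0$ pointwise. Each class in $\cH$ extends naturally to~$\widehat W$, and over $\infty$ the parameter $\lambda$ becomes $\lambda-z$. Define $(\Se a,b)$ as the generating series of equivariant invariants of $\widehat W$ in the classes $\beta_++\beta$, weighted by the Novikov monomial of~$\beta$. The insertions are $a$ pushed forward from the fiber over~$\infty$, $b$ pushed forward from the fiber over~$0$, and any number of copies of~$t$. By properness, the invariants are polynomials in $\lambda$ and~$z$.

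A fixed stable map consists of a section which is constant in a fixed component of the coarse space, and trees in the fibers over $0$ and~$\infty$. Every fixed point flows to $X_+$ along a chain of orbits. So $\beta$ is a nonnegative rational combination of effective classes, and no negative powers of $q,Q$ occur. The nodes over $0$ and $\infty$ contribute $1/(-z-\psi)$ and $1/(z-\psi)$. Summing over the trees gives
\[
(\Se a,b)=\big(D\,e^{-z\partial_\lambda}M_W^\circ(z)a,\;M_W^\circ(-z)b\big),
\]
where $D$ is the contribution of the sections and preserves the summand of each fixed component. By unitarity $M_W^\circ\Se=De^{-z\partial_\lambda}M_W^\circ$, so $\Se$ commutes with~$\Pi_\pm$.

The constant twisted sections of $X_\pm\times\PP^1$ contribute the Poincar\'e pairing of $X_\pm$, as they do for a trivial action, times a factor from~$N_\pm$. Along such a section $N_+$ has no cohomology, while $N_-$ has degree one and sections of weights $x_-$ and $x_-+z$. The sections in $X_-$ have class $\beta_++f$. Comparing with the pairing $(a,b/x_\pm)$, we get $D=x_+$ on $H(X_+)$ and $D=\fq/(x_-+z)$ on $H(X_-)$. The prefactor of $r_-M_W$ contains $\fq^{-\lambda/z}$, whose shift accounts for~$\fq$.
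\end{proof}

\subsection{Results by Givental, Coates and Tseng}
Let $N$ be a line bundle on $X$ pulled back from the coarse space, with weight $w=\pm\lambda$. Put $\rho=c_1(N)$ and $x=w+\rho$. The \textbf{twisted theory} has the pairing $(a,b/x)$, and its virtual classes are divided by the equivariant Euler class of the index bundle of~$N$. For $\bt(z)\in H(X)\otimes\Lambda[[z]]$ vanishing at the origin, put
\[
\cJ(\bt)=z+\bt(z)+\sum_{\beta,j,b}\frac{e^{\delta\cdot\beta}}{j!}
\Big\langle\bt(-\psi),\dots,\bt(-\psi),\frac{\phi_b}{z-\psi}\Big\rangle^{\tw}_{0,j+1,\beta}\phi^b ,
\]
where the bases are now dual for the twisted pairing.

\begin{thm}[\cite{Gi}, \cite{CCIT} Appendix~B]\label{thm:cone}
The image of the derivative of $\cJ$ at $\bt$ is $M^{\circ,\tw}(\delta+\sigma')\,H(X)[[z]]$ for some $\sigma'\in H(X)\otimes\Lambda$ vanishing at the origin.
\end{thm}

Define $G(x)$ by Stirling's series
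\[
\log G(x)=\frac{x-x\log x}{z}-\frac12\log x-\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zx\Big)^{2k-1},
\]
where $B_{2k}$ are the Bernoulli numbers. It satisfies
\begin{equation}\label{eq:G}
G(x-z)=x\,G(x),\qquad G(x)\cdot G(x)|_{z\mapsto-z}=1/x .
\end{equation}

\begin{thm}[Quantum Riemann--Roch \cite{CG,Ts}]\label{thm:QRR}
For $\sigma'$ as above, there are $\sigma\in H(X)\otimes\Lambda$ and $R\in\operatorname{End}H(X)\otimes\Lambda[[z]]$ such that
\[
G(x)M^{\tw}(\delta+\sigma')=w^{-1/2}e^{(w-w\log w)/z}\,M_X(\delta-\rho\log w+\sigma)\,R .
\]
At the origin, $\sigma=\rho-x\log(x/w)$.
\end{thm}

To obtain this form, apply the cited theorem to the multiplicative class with value $(1+\rho/w)^{-1}$ on a line bundle, over $\C[[w^{-1}]]$. It says that
\[
G_0=w^{1/2}e^{(x\log w-w)/z}G(x)
\]
carries the twisted cone, and hence its tangent spaces, to the untwisted ones. By homogeneity, each coefficient in $z$, $\sigma'$ and the Novikov variables is a monomial in~$w$. The remaining factor $w^{-\rho\cdot\beta-1}$ of the inverse Euler class replaces $\delta$ by $\delta-\rho\log w$ and rescales the pairing. The value of $\sigma$ at the origin has only terms with $\deg\ge2$, so the dimension constraint makes the substitution of $\sigma$ well defined.

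\section{Proof of theorems}\label{sec:proof}
Let $X_\pm$ be as in Theorem~\ref{thm:main}, and let $W$ be given by Lemma~\ref{lem:W}. We first identify the images of~$\Pi_\pm$. The localization argument goes back to Givental and Brown; see \cite{Br,FL,I2}.

\begin{prop}\label{prop:ends}
There is a factorization
\begin{equation}\label{eq:factor}
G(x_\pm)\,r_\pm M_W=e^{h_\pm/z}\,M_\pm\Psi_\pm,\qquad M_\pm=M_{X_\pm}(\tau_\pm),
\end{equation}
where $\Psi_\pm$ is a matrix over $\lambda^{-1/2}\Lambda[[z]]$, with the following properties.
\begin{enumerate}[(a)]
\item With the divisor classes restricted nonequivariantly to $X_\pm$,
\[
\tau_\pm=\sum p_i\log q_i+\sum P_j\log Q_j-\rho_\pm\log(\pm\lambda)+\sigma_\pm .
\]
The class $\sigma_\pm\in H(X_\pm)\otimes\Lambda$ has no component along $1$ at $Q=t=0$, and lies in the untwisted sector at the origin.
\item Up to series in $\C[\lambda^{\pm1}][[q]]$ vanishing at $q=0$,
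\[
h_+=\lambda-\lambda\log\lambda,\qquad h_-=-\lambda+\lambda\log(-\lambda)-\lambda\log\fq .
\]
\item $\Psi_\pm^\dagger\Psi_\pm=\Pi_\pm$ and $\Psi_\pm\Psi_\pm^\dagger=1$.
\item $\Psi_\pm\nabla_\xi=(\nabla_\xi+z^{-1}\xi h_\pm)\Psi_\pm$ for $\xi=q_i\partial_{q_i}$, $Q_j\partial_{Q_j}$ and $\partial_{t_a}$.
\item $\sigma_\pm$ and $\Psi_\pm$ are homogeneous of degrees $1$ and $-1/2$. Here $\deg t_a=1-\deg\phi_a$, and the Novikov monomial of $\beta$ has degree $c_1(W)\cdot\beta$.
\end{enumerate}
\end{prop}
\begin{proof}
We omit the sign. By the string equation,
\[
zM_W^\circ1=z+t+\sum_b\corr{\phi_b/(z-\psi)}\phi^b .
\]
We compute its restriction to $X$ by localization. The marked point carrying $\psi$ then maps to~$X$. A component of a fixed stable map either maps to the fixed locus or covers an orbit closure. Call a component of the second kind a leg. Near $X$ the orbits are the fibers of~$N$, so the cotangent line of a leg at a point over $X$ has nonzero weight.

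Let $\bt(z)$ be the sum of $r(t)$ and the contributions in which the marked point lies on a leg. It is regular at $z=0$ and vanishes at the origin. In every other contribution, the marked point lies on a maximal connected subcurve $C_0$ mapped to~$X$. Cut the curve at the nodes where $C_0$ meets legs. Since the genus is zero, the pieces cut off are independent, and they are the maps counted by~$\bt$. The smoothing of each such node has nonzero weight, and its contribution substitutes $-\psi$ for~$z$ in~$\bt(z)$. At twisted nodes the gluing uses the orbifold pairing, as in the splitting axiom~\cite{AGV}. The curve $C_0$ contributes the twisted virtual class of~$X$. Therefore
\[
z\,rM_W^\circ1=\cJ(\bt).
\]
The derivative of the left side in $t_a$ is $rM_W^\circ\phi_a$. By Theorem~\ref{thm:cone}, we get $rM_W^\circ=M^{\circ,\tw}R'$ with $R'$ regular in~$z$. Now apply Theorem~\ref{thm:QRR}, and move the component of $\sigma|_{Q=t=0}$ along $1$ into the scalar exponent. This gives \eqref{eq:factor}, (a) and~(b).

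Part (c) follows from \eqref{eq:G} and the unitarity of $M_W$ and $M_\pm$, and (d) follows from~\eqref{eq:M}. After cancelling prefactors, \eqref{eq:factor} reads $w^{-1/2}G_0rM_W^\circ=M^\circ\Psi$, where $M^\circ=1+O(z^{-1})$ and $\Psi$ has a regular right inverse. Such a factorization is unique, and the left side is homogeneous of degree~$-1/2$. This proves~(e).
\end{proof}

By (c), the projector $\Pi_\pm$ is regular at $z=0$, and $\Psi_\pm$ is an isometry from its image onto $H(X_\pm)[[z]]$. Its value at $z=0$ commutes with all quantum multiplications, so it is multiplication by an idempotent $e_\pm\in\cH\otimes\Lambda$. Define the linear map $d\tau_\pm$ by $\phi_a\mapsto\partial\tau_\pm/\partial t_a$. At $z=0$, part~(d) says
\[
\Psi_\pm(a*b)=d\tau_\pm(a)*\Psi_\pm(b).
\]
Since $\Psi_\pm$ is onto, $\Psi_\pm(1)$ is invertible. It follows that $d\tau_\pm$ gives an isomorphism of algebras
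\begin{equation}\label{eq:ring}
e_\pm*(\cH\otimes\Lambda)\cong QH(X_\pm,\tau_\pm).
\end{equation}
In particular, the derivatives of $\tau_\pm$ in $t$ span $H(X_\pm)$.

The nef and Gorenstein assumptions enter through the next two lemmas. We put $Q^{P/z}=\exp(\sum P_j\log Q_j/z)$.

\begin{lem}\label{lem:local}
At $Q=t=0$, classes of positive degree are nilpotent in $QH(X_\pm,\tau_\pm)$, and this algebra is local over~$\LL$. The entries of $Q^{-P/z}M_\pm$ lie in $\LL[z^{-1}][[Q,t]]$.
\end{lem}
\begin{proof}
At $Q=t=0$, only curves contracted in $B$ contribute, so $c_1(X_\pm)\cdot\beta\le0$. The class $\sigma_\pm$ is even and has no component along~$1$. Since the ages are integers, all its terms have $\deg\ge1$. By the dimension constraint, all terms of $a*b$ have degree at least $\deg a+\deg b$. This proves the first claim. In the same way, the coefficient of $z^{-k}$ in $Q^{-P/z}M_\pm$ raises the degree by at least~$k$. So this matrix is a polynomial in $z^{-1}$ at $Q=t=0$.

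By \eqref{eq:M}, the matrix $F=Q^{-P/z}M_\pm$ satisfies equations of the form
\begin{equation}\label{eq:recursion}
z\,\partial_{t_a}F=FA_a,\qquad z\,Q_j\partial_{Q_j}F+P_jF=FA'_j ,
\end{equation}
where $A_a$ and $A'_j$ are the connection matrices. Both $P_j$ and $A'_j|_{Q=t=0}$ are nilpotent. Hence these equations determine the coefficients of $F$ in $Q,t$ recursively, and each has a pole of finite order in~$z$.
\end{proof}

The following is a relative version of the observation that the point class defines a character of the quantum cohomology of a non-uniruled manifold; compare~\cite{Mc}.

\begin{lem}\label{lem:character}
Let $u\in U$ be very general, and let $C=u\times\PP^1$. Restriction to~$C$, followed by $[0]\mapsto s$, is a homomorphism $\chi\colon\cH\otimes\K\to\K$ for the quantum product at $Q=t=0$.
\end{lem}
\begin{proof}
No rational curve in the coarse space of $X_+$ which is contracted in $B$ passes through~$u$. Otherwise such curves would form a covering family. Gorenstein quotient singularities are canonical and $K_{X_+}$ is nef over~$B$, so the strict transform of a general member in a resolution would have nonnegative canonical degree. This is impossible for a free rational curve.

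Consider a genus zero stable map to $W$ which is contracted by $g$ and meets~$C$. A component meeting $C$ has its generic point in $U\times\PP^1$, and its projection to $U$ is constant by the previous paragraph. By connectedness, the whole image lies in~$C$. Near such maps the moduli space is $U\times\overline{M}_{0,3}(\PP^1,d)$, and it is unobstructed. Hence an invariant of $W$ with one insertion pushed forward from $C$ equals the corresponding invariant of~$C$. So restriction is a homomorphism to the equivariant quantum ring of~$\PP^1$, which is given by~\eqref{eq:conic}.
\end{proof}

The next proposition is the main step.

\begin{prop}\label{prop:key}
There are an idempotent $e\in\cH\otimes\K[[Q,t]]$ and a projector $\Pi$ over $\K[[Q,t,z]]$ such that
\[
\iota_\pm(e)=e_\pm\quad\text{and}\quad\iota_\pm(\Pi)=\Pi_\pm .
\]
\end{prop}
\begin{proof}
First set $Q=t=0$. The finite dimensional algebra $\cH\otimes\K$ is a product of local algebras. Let $e$ be the unit of the factor on which $\chi$ is nonzero. This factor has residue field~$\K$, so it stays local under field extensions. Thus $\iota_\pm(e)$ is the unique primitive idempotent of $\cH\otimes\LL$ on which the extension $\chi_\pm$ of $\chi$ along $\iota_\pm$ is nonzero.

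By \eqref{eq:ring} and Lemma~\ref{lem:local}, the idempotent $e_\pm$ is primitive. At $q=0$ we have $e_\pm=\pi_\pm1$, and $\chi_\pm$ is the restriction to the point $C\cap X_\pm$, because $s_+=\lambda$ and $s_-=0$ there. So the series $\chi_\pm(e_\pm)$ has constant term~$1$. Therefore $e_\pm=\iota_\pm(e)$. Idempotents lift uniquely over $\K[[Q,t]]$ and $\LL[[Q,t]]$, which gives the first equality for all $Q$ and~$t$.

Now write $\Pi_\pm=\sum\Pi_kz^k$ and $e_\pm=\sum e^a\phi_a$, and put $\xi=\sum e^a\partial_{t_a}$. Then $\nabla_\xi=\xi+z^{-1}\Pi_0$. The equation $[\nabla_\xi,\Pi_\pm]=0$ determines the off-diagonal blocks of $\Pi_{k+1}$ with respect to~$\Pi_0$, and $\Pi_\pm^2=\Pi_\pm$ determines the diagonal blocks:
\[
\Pi_{k+1}=-[\Pi_0,\xi\Pi_k]+(1-2\Pi_0)\sum_{i=1}^k\Pi_i\Pi_{k+1-i}.
\]
Define $\Pi$ by the same recursion, starting from~$e$. Then $\iota_\pm(\Pi)=\Pi_\pm$, and $\Pi$ is a projector since $\iota_+$ is injective.
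\end{proof}

The equivariant connection has no component in the $\lambda$ or $z$ direction. We recover these components from the Seidel operator. Put
\[
\kappa=s\,\exp\Big(\sum_{j\ge1}\frac{(-z)^j}{(j+1)!}\,\partial_\lambda^j\log s\Big)\in\K[[z]].
\]
On $\QDM(X_\pm,\tau_\pm)$, the operator $z\nabla_{\partial_\lambda}$ commutes with $Q,t,z$, and it is nilpotent modulo these variables by Lemma~\ref{lem:local}. So its exponential is defined over $\LL[[Q,t,z]]$.

\begin{prop}\label{prop:log}
We have $q_i\partial_{q_i}h_\pm=\iota_\pm\chi(p_i)$ and
\[
\Psi_\pm\,\Se=\iota_\pm(\kappa)\exp(-z\nabla_{\partial_\lambda})\,\Psi_\pm .
\]
\end{prop}
\begin{proof}
Take $\xi=q_i\partial_{q_i}$ in Proposition~\ref{prop:ends}~(d) and set $Q=t=z=0$. Since $\xi\tau_\pm$ is nilpotent, $\xi h_\pm$ is the only eigenvalue of $p_i*$ on the local factor defined by~$e_\pm$. This eigenvalue is $\iota_\pm\chi(p_i)$.

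We have $\chi(p_i)=(p_i\cdot f)(s-\lambda)$, and \eqref{eq:conic} gives
\[
-\partial_\lambda\chi(p_i)=(p_i\cdot f)\frac{s-\lambda}{2s-\lambda}=q_i\partial_{q_i}\log s .
\]
So the ratio $\exp(-\partial_\lambda h_\pm)/s_\pm$ is independent of~$q$. By Proposition~\ref{prop:ends}~(b), the leading terms of $\exp(-\partial_\lambda h_\pm)$ are $\lambda$ and $-\fq/\lambda$. Hence the ratio is~$1$, and Taylor's formula gives
\[
e^{-z\partial_\lambda}\,e^{h_\pm/z}=e^{h_\pm/z}\,\iota_\pm(\kappa)\,e^{-z\partial_\lambda}.
\]
By Proposition~\ref{prop:shift} and \eqref{eq:G}, the left side of~\eqref{eq:factor} intertwines $\Se$ with $e^{-z\partial_\lambda}$. Also $e^{-z\partial_\lambda}M_\pm=M_\pm\exp(-z\nabla_{\partial_\lambda})$ by~\eqref{eq:M}. Substituting these identities in~\eqref{eq:factor} proves the formula.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
(a) Let $Z=e*(\cH\otimes\K[[Q,t]])$. The statement about $Z$ follows from \eqref{eq:ring} and Proposition~\ref{prop:key}. Let $\cV$ be the image of~$\Pi$, with the pairing of~$W$. It is a summand of a free module over a local ring, so it is free. The maps $\Psi_\pm$ are isometries from $\iota_\pm^*\cV$ onto $\QDM(X_\pm,\tau_\pm)$. It remains to define a connection $\nabla^\cV$ which both of them respect.

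The connection of~$W$, the grading operator and $\Se$ commute with~$\Pi$, as one checks after applying~$\iota_+$. In the $Q$ and $t$ directions let $\nabla^\cV$ be the connection of~$W$, and put
\[
\nabla^\cV_{q_i\partial_{q_i}}=\nabla_{q_i\partial_{q_i}}-z^{-1}\chi(p_i),\qquad
z\nabla^\cV_{\partial_\lambda}=-\log(\kappa^{-1}\Se).
\]
The operator $\kappa^{-1}\Se-1$ on $\cV$ commutes with $Q,t,z$ and is nilpotent modulo them, by Proposition~\ref{prop:log}. So the logarithm converges. By Propositions \ref{prop:ends}~(d) and~\ref{prop:log}, the injective maps $\Psi_\pm\iota_\pm$ intertwine these operators with the connection of $\QDM(X_\pm,\tau_\pm)$.

For the $z$ direction, let
\[
\cE=\lambda\partial_\lambda+\sum(\deg q_i)q_i\partial_{q_i}+\sum(\deg Q_j)Q_j\partial_{Q_j}+\sum(\deg t_a)t_a\partial_{t_a}.
\]
Since $c_1(W)|_{X_\pm}-\rho_\pm=c_1(X_\pm)$, Proposition~\ref{prop:ends} gives $\cE\tau_\pm=E$. So on $\QDM(X_\pm,\tau_\pm)$ we have
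\[
\nabla_{z\partial_z}=(z\partial_z+\cE+\mu)-\nabla_\cE .
\]
Define $\nabla^\cV_{z\partial_z}$ by the same formula, with $\mu\phi_a=(\deg\phi_a-\frac{n+1}2)\phi_a$. Since $\Psi_\pm$ has degree $-1/2$, it respects this operator too. The Leibniz rule, flatness and compatibility with the pairing hold on $\cV$ because they hold after applying $\Psi_+\iota_+$.

(b) In a basis of~$\cV$, the map $F_\pm=Q^{-P/z}M_\pm\Psi_\pm$ is an invertible matrix over $\LL((z))[[Q,t]]$, by Lemma~\ref{lem:local}. Let $F_\pm^0$ and $\cV^0$ be the restrictions of $F_\pm$ and $\cV$ to $Q=t=0$. By~\eqref{eq:M}, the map $F^0_\pm$ carries $\nabla^\cV_{z\partial_z}$ to $z\partial_z+\mu-c_1/z$. The generalized eigenspaces of this operator on $H(X_\pm)\otimes\LL((z))$ are the homogeneous parts, where $\LL$ is given degree zero. They are finite dimensional, and those for the eigenvalues $0$ and $1/2$ together provide a basis over $\LL((z))$.

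Let $V\subset\cV^0[z^{-1}]$ be the sum of the generalized eigenspaces for $0$ and~$1/2$. Vectors of Laurent series which are independent over $\K$ remain so over~$\LL$, so $V$ is finite dimensional. Applying a $\K$-linear functional $\LL\to\K$ coefficientwise to a generalized eigenvector over $\LL$ gives one over~$\K$. Hence $V\otimes\LL$ is the full sum of these two eigenspaces over~$\LL$.

By flatness, $V$ is an integrable differential module over~$\K$, and $F_\pm^0|_V$ are two fundamental solutions of it. Let $\K_\pm\subset\LL$ be generated over $\iota_\pm(\K)$ by their entries. Since the constants of $\LL$ are~$\C$, both are Picard--Vessiot fields of~$V$. Such a field is unique up to differential isomorphism over~$\K$ (\cite{PS}, Appendix~D). This gives~$\theta$. Put
\[
\U=F_-^0\,\theta(F_+^0)^{-1}.
\]
This map has constant coefficients, and it preserves the degree and the pairing. It commutes with $P_j$, because $F_\pm^0$ carries the residue of $z\nabla^\cV_{Q_j\partial_{Q_j}}$ to~$P_j$.

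The matrices $F_\pm$ satisfy \eqref{eq:recursion} with the connection matrices of~$\cV$. By the recursion, $F_\pm$ has coefficients in $\K_\pm$ and
\begin{equation}\label{eq:U}
F_-=\U\,\theta(F_+).
\end{equation}
The inverse of $\Psi_\pm$ on $\iota_\pm^*\cV$ is the unique matrix $R$, regular in~$z$, with $F_\pm R=1+O(z^{-1})$. Applying a $\K_\pm$-linear retraction $\LL\to\K_\pm$ to this condition shows that $R$ has coefficients in~$\K_\pm$. Hence so does $M_\pm$, with $\log Q_j$ regarded as a variable. Now \eqref{eq:U} gives $M_-^{-1}\U\,\theta(M_+)=\Psi_-\theta(\Psi_+)^{-1}$, which is an invertible power series in~$z$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main2}}]
(a) We follow the hard Lefschetz argument of~\cite{CIT}. Let $\omega$ be the pullback of the ample class, and write $\U=\sum\U_kz^k$. The map $\U_k$ has degree $-k$ and commutes with~$\omega$. By hard Lefschetz, $\operatorname{Hom}(H(X_+),H(X_-))$ is an $\mathfrak{sl}_2$-module, and $\U_k$ is a vector of weight $-2k$ killed by the raising operator. So $\U_k=0$ for $k>0$, and $\U_0$ is a graded isometry. We have $\U_0(1)=\epsilon1$ for a scalar~$\epsilon$. Since $\int_{X_+}\omega^n=\int_{X_-}\omega^n\ne0$, we get $\epsilon^2=1$. Changing the sign of $\U$ if necessary, we may assume $\epsilon=1$.

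The power series $M_-^{-1}\U\,\theta(M_+)$ has no positive powers of~$z$, so it equals~$\U_0$. Thus
\[
M_-\U_0=\U\,\theta(M_+).
\]
Apply this to $1$ and compare the coefficients of~$z^{-1}$. We get $\tau_-=\U_0\theta(\tau_+)+c$ with $c=\U_{-1}(1)$. Differentiating the displayed identity in $t_a$ shows that $\U_0$ intertwines $\theta(\partial_{t_a}\tau_+*)$ with $\partial_{t_a}\tau_-*$. The derivatives $\partial_{t_a}\tau_+$ span $H(X_+)$, so $\U_0$ respects the products.

(b) The orbifold $X$ is Gorenstein. Take $X_+=Y$ and $X_-=X$, and let $B$ be the coarse space of~$X$. The age of each sector is half of its codimension, so an ample class satisfies hard Lefschetz on~$H(X)$. The symplectic form extends to~$Y$~\cite{Be}, and it is nondegenerate because the resolution is crepant. Hence $Y\to B$ is semismall~\cite{Ka}, and the pullback of an ample class satisfies hard Lefschetz on $H^*(Y)$~\cite{dCM}. So (a) applies.

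The invariants of a holomorphic symplectic variety vanish in every nonzero curve class~\cite{KL}. Thus $*_{\tau_+}$ is the cup product, whose structure constants are fixed by~$\theta$. We obtain
\[
\U_0(a\cup b)=\U_0a*_{\tau_-}\U_0b
\]
in $H(X)\otimes\Lambda$. Evaluate this at the origin. Only curves of degree zero remain, and $\sigma_-$ lies in the untwisted sector. A degree zero primary invariant with at least four insertions vanishes if one of them is untwisted, since the virtual class and the integrand are pulled back by the map forgetting that point. So the right side becomes the Chen--Ruan product.
\end{proof}

\section{Examples}\label{sec:example}
We first apply Theorem~\ref{thm:main2} to Hilbert schemes, and then test the two assumptions of Theorem~\ref{thm:main}.

\begin{exmp}
Let $\Sigma$ be any smooth projective surface. The Hilbert scheme $\Sigma^{[k]}$ is a semismall crepant resolution of the coarse space of $[\Sigma^k/\mathfrak S_k]$, and the age of each sector is half of its codimension. So Theorem~\ref{thm:main2}~(a) applies. The big quantum products of $\Sigma^{[k]}$ and $[\Sigma^k/\mathfrak S_k]$ agree after an affine change of variables and continuation. If $\Sigma$ is a K3 or abelian surface, part~(b) recovers over $\C$ the ring isomorphism of \cite{LS,FG}.
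\end{exmp}

Both canonical classes have to be nef over the base.

\begin{exmp}
Let $X_+=B=\PP^2$, and let $X_-$ be its blow-up at a point. The cohomology groups have ranks $3$ and~$4$, so the conclusion of Theorem~\ref{thm:main} fails. Lemma~\ref{lem:character} still holds. However, the exceptional curve has positive Chern number, and the idempotent $e_-$ is no longer primitive.
\end{exmp}

The integrality of the ages is needed as well.

\begin{exmp}
Let $X_+=\PP(1,1,3)$, let $B$ be its coarse space, and let $X_-$ be the minimal resolution, which is the third Hirzebruch surface. The exceptional curve has canonical degree~$1$, so both canonical classes are nef over~$B$. The ranks of $H(X_+)$ and $H(X_-)$ are $5$ and~$4$. Here $X_+$ has a sector of age~$2/3$, and the degree estimate in Lemma~\ref{lem:local} does not apply.
\end{exmp}

\end{document}
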